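\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\shL}{\mathcal{L}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ra}{\rightarrow}
\newcommand{\con}{\rightsquigarrow}

\begin{document}

\title[A tame Belyi theorem]
      {A tame Belyi theorem in every transcendence degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the least number of branch points of a tame function on a
curve of positive genus in characteristic $p>0$ is exactly $d+3$, where
$d$ is the transcendence degree of its moduli field. The case $d=0$ is
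the known analog of Belyi's Theorem. In particular, four branch points
suffice for every curve over a global function field, and every
subvariety of $M_g$ in characteristic $p$ is dominated by a tame Hurwitz
space of the same dimension.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth proper curve of genus $g\geq 1$ over an algebraically
closed field of characteristic $p>0$. A \emph{tame function} on $X$ is a
finite generically \'etale map $X\ra\PP^1$ whose ramification indices are
prime to $p$. By Grothendieck's theory of the tame fundamental group,
such a map is rigid once its branch points are fixed. So if the moduli
field of $X$ has transcendence degree $d$ over $\FF_p$, each tame
function on $X$ has at least $d+3$ branch points. This paper is about
the converse:
\emph{Does $X$ carry a tame function with only $d+3$ branch points?}

For $d=0$ this is the analog of Belyi's Theorem \cite{Belyi}. Sa{\"\i}di
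\cite{Saidi} proved it for odd $p$, starting from the simply ramified
functions of Fulton \cite{Fulton}. In characteristic two, the difficulty
is to find any tame function. This led Schr\"oer \cite{Schroeer} to study
curves with only triple ramification, and he showed that they fill a
subset of $M_g$ of dimension at least $2g-3$. Sugiyama and Yasuda
\cite{SY} then constructed tame functions on all curves in characteristic
two; see also \cite{AT}. Kedlaya, Litt, and Witaszek \cite{KLW} showed
that a tame function with three branch points exists over any given
finite field of definition.

In these results the number of branch points is reduced by a power map,
which works because all nonzero elements of $\overline{\FF}_p$ are roots
of unity. The argument breaks down for $d\geq 1$. The question whether
four branch points suffice over function fields has been raised
informally before. In characteristic zero it is related to the work of
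Diaz, Donagi, and Harbater \cite{DDH}, and to Braungardt's question
\cite{Braungardt} on Belyi's Theorem in higher dimensions. To my
knowledge, no bound independent of the curve was known even for curves
over $\FF_p(t)$. Tameness is essential here: if wild ramification is
allowed, a single branch point always suffices (see \cite{Kedlaya}).

Our main result answers the question affirmatively for all $p$ and all
$d$. One can even prescribe the branch points. Suppose that $p$ is odd,
and let $B\subset\PP^1$ be a finite set containing $0,1,\infty$. We prove
in Theorem \ref{main} that
\emph{$X$ admits a tame function branched only in $B$ if and only if $X$
is definable over the separable closure of $\FF_p(B)$.}
Up to a Frobenius twist, this holds for $p=2$ as well. For odd $p$, the
bound $d+3$ is also attained over the ground field itself (Theorem
\ref{ground field}). For example, every curve over a global function
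field $F$ of odd characteristic has a tame function defined over $F$ with
at most four branch points, all of them rational.

As in Belyi's proof, we start with an arbitrary tame function and compose
it with rational maps that simplify its branch locus. The new ingredient
is a polynomial that undoes addition. Let $W$ be an $\FF_q$-vector space
with basis $v_1,\ldots,v_n$, where $q$ is large compared to $n$. The
additive polynomial with kernel $W$ collapses $W$ to a point, but it is
wildly ramified at infinity. We modify it to a \emph{tame} polynomial
that is ramified only at $W$ and $\infty$, and that sends $W$ into the
union of the lines $\FF_qv_i$. The map $x\mapsto 1/x$ undoes inversion
and takes lines to lines. By Hua's identity, sums and inverses generate
products. Hence we can dismantle any finite collection of rational
functions in $t_1,\ldots,t_d$ until only the lines $\FF_q$ and $\FF_qt_i$
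are left, and a power map collapses these.

The method has two limitations. It is specific to positive
characteristic, and says nothing about the corresponding question over
$\overline{\mathbb{Q}(t)}$. It also produces large ramification indices,
whereas for $d=0$ in characteristic zero Buonerba \cite{Buonerba} has
recently shown that the indices can be bounded.

The paper is organized as follows. Section \ref{tame} recalls the
existence and rigidity of tame functions. In Section \ref{rational} we
make the branch points rational over a given subfield. Section
\ref{additive} contains the key construction, which contracts a vector
space to its coordinate lines. In Section \ref{fields} we pass from
vector spaces to fields. The main results are proved in Section
\ref{few}. The final section gives applications to Hurwitz spaces and
tame fundamental groups.

\section{Tame functions and contraction of finite sets}
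\label{tame}

Fix an algebraically closed field $K$ of characteristic $p>0$. All other
fields are regarded as subfields of $K$, unless they are local fields or
function fields of curves. We write $F^s\subset\overline{F}$ for the
separable and algebraic closures of $F$ in $K$. The letter $q$ always
denotes a power of $p$. \emph{Curves} are smooth, proper, and
geometrically connected. Ramification points, their indices, and the
set $\Br(f)$ of branch points of a map $f$ are taken over $K$.

Let $X$ be a curve over $K$ and $S\subset X(K)$ a finite set. The pair
$(X,S)$ is \emph{definable over $F$} if it is the base change of a curve
over $F$ endowed with a set of $F$-rational points. We need two known
facts. The first concerns existence.

\begin{proposition}
\label{existence}
Let $X$ be a curve over a field $F$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item If $p$ is odd and $F$ is infinite, there is a tame function
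$X\ra\PP^1_F$ whose ramification divisor is \'etale over $F$.
\item If $F$ is algebraically closed, there is a tame function
$X\ra\PP^1_F$.
\end{enumerate}
\end{proposition}

\proof
The first assertion goes back to Fulton \cite{Fulton}; we recall the
argument. Choose an invertible sheaf $\shL$ of degree at least $2g+2$,
and consider pairs $s_0,s_1\in H^0(X,\shL)$. Having a common zero at a
given point imposes two independent linear conditions on the pair.
Having a triple zero of $\lambda_0s_0+\lambda_1s_1$ at a given point, for
given $[\lambda_0,\lambda_1]\in\PP^1$, imposes three. These data vary in
dimension one and two, respectively. So the pairs for which neither
happens contain a dense open subset of an affine space, and hence an
$F$-rational pair. The resulting map has ramification indices at most
two. As $p\geq 3$, it is tame and its ramification divisor is
geometrically reduced.

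Assertion (ii) follows for odd $p$. For $p=2$ it is the main result of
Sugiyama and Yasuda \cite{SY}.
\qed

\medskip
The second fact is rigidity.

\begin{proposition}
\label{rigidity}
Let $F\subset K$ be separably closed and $B\subset\PP^1(F)$ be finite. If
$f:X\ra\PP^1_K$ is a tame function with $\Br(f)\subset B$, then $X$ and
$f$ descend to $F$, and all points of $f^{-1}(B)$ are $F$-rational in
this model.
\end{proposition}

\proof
The tame fundamental group of $\PP^1-B$ does not change under extensions
of algebraically closed fields (\cite{SGA1}, Expos\'e XIII; see also
\cite{OV}). So the assertion holds over $\overline{F}$, and hence over a
finite purely inseparable extension $F'$ of $F$. The \'etale covering of
$\PP^1_{F'}-B$ descends to $F$, by topological invariance of the \'etale
site. Let $z$ be a local parameter over $F$ at a point of $B$. Since $F'$
is separably closed, the covering induces over $F'((z))$ a product of
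fields $F'((z^{1/e}))$ with $e$ prime to $p$. The extension
$F((z))\subset F'((z))$ is purely inseparable, so the descended covering
induces the corresponding product of fields $F((z^{1/e}))$. Therefore the
normalization of $\PP^1_F$ in it is smooth, with rational points over
$B$. This is the required model.
\qed

\medskip
Let $A$ and $A'$ be finite subsets of $\PP^1(K)=K\cup\{\infty\}$. We say
that $A$ \emph{contracts to} $A'$, and write $A\con A'$, if there is a
tame function $f\in K(x)$ with
$$
f(A)\cup\Br(f)\subset A'.
$$
If we can choose $f\in E(x)$ for a subfield $E$, we say that $A$
contracts to $A'$ \emph{over $E$}. Composites of tame functions are tame,
so the relation is transitive. An inclusion $A\subset A'$ is a
contraction. If $h:X\ra\PP^1$ is a tame function and $f$ contracts
$\Br(h)\cup h(S)$ to $B$, then $f\circ h$ is a tame function that is
branched only in $B$ and maps $S$ into $B$. Our task is therefore to
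contract finite sets.

For a finite set $T\subset K^\times$ we write $\langle T\rangle_q$ for
its $\FF_q$-linear span, and put
$$
C_q(T)=\{0,\infty\}\cup\{ct\mid c\in\FF_q^\times,\ t\in T\}.
$$
The map $x\mapsto 1/x$ shows that
\begin{equation}
\label{inversion}
C_q(T^{-1})\con C_q(T)\quad\text{and}\quad C_q(T)\con C_q(T^{-1})
\quad\text{over $\FF_p$},
\end{equation}
where $T^{-1}=\{1/t\mid t\in T\}$.

\section{Removal of irrational points}
\label{rational}

Belyi made the branch points rational by using minimal polynomials. These
may be wildly ramified in our situation. Instead we use a linear family
of polynomials that all have the same ramification points. That such
families exist in characteristic $p$ is well known; compare
\cite{Osserman}.

Suppose $q>2$. For $c\in\FF_q$ put
$$
\varphi_c(x)=\Bigl(\frac{x^q-x}{x-c}\Bigr)^{q-1}
=\bigl((x-c)^{q-1}-1\bigr)^{q-1}.
$$

\begin{lemma}
\label{family}
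Let $b_c\in K$, $c\in\FF_q$, be scalars with $\sum b_c\neq 0$. Then
$f=\sum b_c\varphi_c$ is a tame function of degree $(q-1)^2$, and its set
of ramification points is $\FF_q\cup\{\infty\}$.
\end{lemma}

\proof
Each $\varphi_c$ is monic of degree $(q-1)^2$. So $f$ has this degree,
which is also its ramification index at infinity. Writing
$u=(x-c)^{q-1}-1$, we compute
$$
\varphi_c'=u^{q-2}(x-c)^{q-2}=(x^q-x)^{q-2}.
$$
Thus $f'=(\sum b_c)(x^q-x)^{q-2}$. It follows that the finite
ramification points are the elements $c'\in\FF_q$, and that their indices
are at most $q-1$. On the other hand, $\varphi_c-\varphi_c(c')$ is
divisible by $(x-c')^{q-1}$. This is clear from the first expression for
$\varphi_c$ if $c\neq c'$, and from the second if $c=c'$. So the indices
equal $q-1$.
\qed

\begin{proposition}
\label{irrational}
Let $E\subset K$ be a subfield and $A\subset\PP^1(E^s)$ a finite set.
Then there are a finite nonempty set $T\subset E^\times$ and a power $q$
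of $p$ such that $A$ contracts over $E$ to
$\langle T\rangle_q\cup\{\infty\}$.
\end{proposition}

\proof
We may enlarge $A$ and assume that it is stable under $\Gal(E^s/E)$.
Choose $q>\max(|A|,2)$, and let $A_0$ be the complement of
$\FF_q\cup\{\infty\}$ in $A$. For $a\in A_0$ we have
$$
\sum_c b_c\varphi_c(a)=(a^q-a)^{q-1}\epsilon_a(b),
\quad\text{where}\quad
\epsilon_a(b)=\sum_c b_c\,\frac{a-c}{a^q-c}.
$$
We claim that there is a tuple $b=(b_c)$ with entries in $E^s$ such that
$\epsilon_a(b)=0$ for all $a\in A_0$, but $\sum b_c\neq 0$. Otherwise the
linear form $\sum b_c$ is a linear combination $\sum\lambda_a\epsilon_a$.
This means that the rational function
$$
R(z)=-1+\sum_{a\in A_0}\lambda_a\,\frac{a-z}{a^q-z}
$$
vanishes at all $c\in\FF_q$. Its numerator has degree at most $|A_0|<q$,
so $R=0$. The points $a^q$ are pairwise distinct and $a\neq a^q$, so $R$
has a pole at $a^q$ whenever $\lambda_a\neq0$. Hence all $\lambda_a$
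vanish and $R=-1$, a contradiction.

Consider the $E^s$-vector space of polynomials $\sum b_c\varphi_c$ that
vanish on $A_0$. It is stable under $\Gal(E^s/E)$, because this group
permutes the $\varphi_c$ and the elements of $A_0$. By Galois descent it
is spanned by polynomials in $E[x]$. By the claim, one of these, say $f$,
has $\sum b_c\neq 0$. According to Lemma \ref{family}, $f$ is tame and
$$
f(A)\cup\Br(f)\subset f(\FF_q)\cup\{0,\infty\}.
$$
Now take for $T$ the set of nonzero coefficients of $f$.
\qed

\section{Contraction of vector spaces}
\label{additive}

Write $q=p^s$. If $s\geq p$, let $\nu(q)$ be the number of monic
irreducible polynomials of degree $s$ over $\FF_p$. For $s<p$ we put
$\nu(q)=0$. Note that $\nu(q)$ tends to infinity with $q$. The following
result is the heart of the paper.

\begin{proposition}
\label{linear}
Let $T\subset K^\times$ be a nonempty finite set with $|T|\leq\nu(q)$.
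Then $\langle T\rangle_q\cup\{\infty\}$ contracts over $\FF_p(T)$ to
$C_q(T)$.
\end{proposition}

\proof
Choose a basis $v_1,\ldots,v_n\in T$ of the $\FF_q$-vector space
$W=\langle T\rangle_q$, and put $D=q^n$. We first express the coordinate
functions on $W$ by polynomials in $x^q$. A nonzero $K$-linear
combination of $x^q,x^{q^2},\ldots,x^{q^n}$ is $\FF_q$-linear, and it is
the $q$-th power of a polynomial of degree at most $q^{n-1}$. So it
cannot vanish on all of $W$. In other words, the Moore matrix
$(v_i^{q^j})_{1\leq i,j\leq n}$ is invertible. Hence there are unique
linear combinations $L_1,\ldots,L_n$ of $x^q,\ldots,x^{q^n}$ with
$L_i(v_j)=\delta_{ij}$, and their coefficients lie in $\FF_p(T)$. We have
$L_i(w)\in\FF_q$ and $w=\sum L_i(w)v_i$ for all $w\in W$. Put
\begin{equation}
\label{P}
P(x)=x-\sum_{i=1}^n v_iL_i(x).
\end{equation}
This polynomial vanishes on $W$, has derivative $P'=1$, and has degree at
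most $D$. So its degree is $D$, and its roots are the elements of $W$,
each with multiplicity one.

The polynomial $L=L_1$ vanishes at $q^{n-1}$ points of $W$ with
multiplicity at least $q$, so it has degree $D$ as well. Let $G$ be the
scalar multiple of $P$ that has the same leading coefficient as $L$. The
difference $G-L$ is a linear combination of $x,x^q,\ldots,x^{q^{n-1}}$,
whence
\begin{equation}
\label{GL}
\deg(G-L)\leq D/q.
\end{equation}

Next, put $m=q-p$. This is a positive multiple of $p$, because $s\geq p$.
Choose distinct monic irreducible polynomials
$\mu_1,\ldots,\mu_n\in\FF_p[y]$ of degree $s$. They divide $y^q-y$, so
$$
\beta_i(y)=y^{s-p}\,\frac{y^q-y}{\mu_i(y)}\in\FF_p[y]
$$
is a monic polynomial of degree $m$. For $\alpha\in\FF_q$, the value
$\beta_i(\alpha)\in\FF_q$ can be nonzero only if $\mu_i(\alpha)=0$. For
given $\alpha$ this happens for at most one index $i$.

We shall show that the desired contraction is
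\begin{equation}
\label{f}
f=P\,G^m+\sum_{i=1}^n v_i\,\beta_i(L)\,L_i.
\end{equation}
Its coefficients lie in $\FF_p(T)$. There are three things to check.

\emph{Finite ramification points.}
The sum in \eqref{f} is a polynomial in $x^q$, and $G^m$ is a $p$-th
power. Thus $f'=G^m$, and the finite ramification points are the elements
$w\in W$. At such a point, $PG^m$ vanishes to order $m+1<q$. The sum in
\eqref{f} differs from its value at $w$ by a multiple of $(x-w)^q$. So
the ramification index at $w$ is $m+1$, which is prime to $p$.

\emph{The point at infinity.}
Using \eqref{P}, we obtain
\begin{equation}
\label{error}
f-xL^m=P\,(G^m-L^m)+\sum_{i=1}^n v_i\,\bigl(\beta_i(L)-L^m\bigr)L_i.
\end{equation}
Since $\beta_i$ is monic of degree $m$, the factor $\beta_i(L)-L^m$ has
degree at most $(m-1)D$. By \eqref{GL}, the polynomial $G^p-L^p=(G-L)^p$
has degree at most $D$. It divides $G^m-L^m$, with a quotient of degree
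at most $(m-p)D$. So $G^m-L^m$ also has degree at most $(m-1)D$. As $P$
and the $L_i$ have degree at most $D$, the right hand side of
\eqref{error} has degree at most $mD$. Therefore
$$
\deg(f)=\deg(xL^m)=mD+1.
$$
This is the ramification index at infinity, and it is prime to $p$. Hence
$f$ is tame.

\emph{The values.}
For $w\in W$ we have $P(w)=0$, so
$$
f(w)=\sum_{i=1}^n\beta_i(L(w))\,L_i(w)\,v_i.
$$
The coefficients $\beta_i(L(w))L_i(w)$ lie in $\FF_q$, and at most one of
them is nonzero. Thus $f(w)\in\FF_qv_i$ for some $i$. So $f$ maps
$W\cup\{\infty\}$ into $C_q(T)$, and it is unramified outside
$W\cup\{\infty\}$.
\qed

\section{From vector spaces to fields}
\label{fields}

We now combine Proposition \ref{linear} with inversion. The link to
multiplication is Hua's identity \cite{Hua}, which we use in the form
\begin{equation}
\label{hua}
\frac{1}{a+a^2/b}=\frac1a-\frac1{a+b}.
\end{equation}
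Call $z\in K^\times$ \emph{elementary over $T$} if $z=a+b$ or $z=a^2/b$
for some $a,b\in T$.

\begin{lemma}
\label{step}
Let $T\subset K^\times$ be a finite set with $|T|+2\leq\nu(q)$, and let
$z$ be elementary over $T$. Then $C_q(T\cup\{z\})$ contracts over
$\FF_p(T)$ to $C_q(T)$.
\end{lemma}

\proof
Suppose that $U,U'\subset K^\times$ are finite, with $U$ nonempty,
$U'\subset\langle U\rangle_q$, and $|U|\leq\nu(q)$. Then $C_q(U')$ is
contained in $\langle U\rangle_q\cup\{\infty\}$, so Proposition
\ref{linear} gives
\begin{equation}
\label{span}
C_q(U')\con C_q(U)\quad\text{over $\FF_p(U)$}.
\end{equation}
This settles the case $z=a+b$. It also settles the case $z=a^2/b$ with
$a+b=0$, for then $z=-a$.

Now let $z=a^2/b$ with $a+b\neq0$. Then $a+z\neq 0$. Put
$T_1=T\cup\{a+b\}$ and $T_2=T_1\cup\{a+z\}$. We have
$z\in\langle T_2\rangle_q$ and $T_1\subset\langle T\rangle_q$, and
\eqref{hua} gives $T_2^{-1}\subset\langle T_1^{-1}\rangle_q$. Applying
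\eqref{span} and \eqref{inversion} alternately, we get
$$
C_q(T\cup\{z\})\con C_q(T_2)\con C_q(T_2^{-1})\con C_q(T_1^{-1})
\con C_q(T_1)\con C_q(T).
$$
All these contractions are over $\FF_p(T)$.
\qed

\medskip
Let $B\subset\PP^1(K)$ be a finite set containing $0,1,\infty$, and write
$B^\times=B-\{0,\infty\}$. Let $\FF_p(B)$ be the field generated by
$B^\times$. We define
$$
E_B=\begin{cases}
\FF_p(B) & \text{if $p$ is odd,}\\
\FF_2(b^2\mid b\in B^\times) & \text{if $p=2$.}
\end{cases}
$$

\begin{proposition}
\label{to lines}
Let $A\subset\PP^1(E_B^s)$ be a finite set. Then there are arbitrarily
large $q$ such that $A$ contracts over $\FF_p(B)$ to $C_q(B^\times)$.
\end{proposition}

\proof
Let $J\subset\FF_p(B)$ be the smallest subset that contains $0$ and
$B^\times$, is closed under addition, and contains $a^2/b$ for all
nonzero $a,b\in J$. We first check that $E_B\subset J$. The set $J$ is an
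$\FF_p$-vector space containing $1$. With $a$ and $b\neq0$ it therefore
contains $1/b$, $a^2$, and $a^2b$. If $p$ is odd, it also contains
$ab=((a+b)^2-a^2-b^2)/2$. Then $J$ is a field, and $J=E_B$. If $p=2$, we
see by induction on the degree that $J$ contains all monomials in the
squares $b^2$, $b\in B^\times$. So it contains the ring $R$ generated by
these squares. For $u,v\in R$ with $v\neq 0$ it then contains
$(1/v)^2\cdot uv=u/v$. Again $E_B\subset J$.

By Proposition \ref{irrational}, the set $A$ contracts over $E_B$ to
$\langle T\rangle_{q_0}\cup\{\infty\}$, for some finite set
$T\subset E_B^\times$ and some $q_0$. Since $T\subset J$, there is a
chain of finite sets
$$
B^\times=T_0\subset T_1\subset\ldots\subset T_l\subset\FF_p(B)^\times
$$
with $T\subset T_l$, where $T_{j+1}$ arises from $T_j$ by adjoining one
element that is elementary over $T_j$. Having fixed this chain, let $q$
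be any power of $q_0$ with $\nu(q)\geq|T_l|+2$. Proposition \ref{linear}
and Lemma \ref{step} give contractions
$$
A\con\langle T_l\rangle_q\cup\{\infty\}\con C_q(T_l)\con C_q(T_{l-1})
\con\ldots\con C_q(T_0)
$$
over $\FF_p(B)$.
\qed

\medskip
The tame function $x^{q-1}$ contracts $C_q(B^\times)$ to the set of
$(q-1)$-th powers of the points of $B$. To reach $B$ itself, we first
have to extract roots. The number of elementary steps needed for this
depends on $q$, but the size of the sets involved does not.

\begin{proposition}
\mbox{}\label{roots}%
If $\nu(q)\geq|B^\times|+3$, then $C_q(B^\times)$ contracts to $B$.
\end{proposition}

\proof
Write $B^\times=\{1,t_1,\ldots,t_r\}$, choose $z_i\in K$ with
$z_i^{q-1}=t_i$, and put $U=\{1,z_1,\ldots,z_r\}$. The map $x^{q-1}$
contracts $C_q(U)$ to $B$. So it suffices to show
$C_q(B^\times)\con C_q(U)$, and we may assume $r\geq1$. For
$1\leq i\leq r$ and $0\leq j\leq q-2$ put
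$$
U_{i,j}=\{1,\ t_1,\ldots,t_{i-1},\ z_i^{\,j},\ z_i^{\,j+1},\
z_{i+1},\ldots,z_r\}.
$$
These sets have at most $|B^\times|+1$ elements. The power
$z_i^{\,j+2}=(z_i^{\,j+1})^2/z_i^{\,j}$ is elementary over $U_{i,j}$, so
Lemma \ref{step} gives $C_q(U_{i,j+1})\con C_q(U_{i,j})$ for $j<q-2$.
Moreover,
$$
U_{1,0}=U,\qquad U_{i+1,0}\subset U_{i,q-2}\ \text{ for $i<r$},\qquad
B^\times\subset U_{r,q-2}.
$$
The assertion follows by transitivity.
\qed

\medskip
Propositions \ref{to lines} and \ref{roots} together give:

\begin{corollary}
\label{contraction}
Every finite subset of $\PP^1(E_B^s)$ contracts to $B$.
\end{corollary}

\section{Curves with few branch points}
\label{few}

We can now state and prove our main theorem. For $B\subset\PP^1(K)$, let
$B^{1/p^n}$ be the set of $p^n$-th roots of its points, with $\infty$
left fixed.

\begin{theorem}
\label{main}
Let $K$ be an algebraically closed field of characteristic $p>0$, let
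$B\subset\PP^1(K)$ be a finite set containing $0,1,\infty$, and put
$F=\FF_p(B)$. Let $X$ be a curve over $K$ and $S\subset X(K)$ a finite
set.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The pair $(X,S)$ is definable over $\overline{F}$ if and only if
there are an integer $n\geq 0$ and a tame function $f:X\ra\PP^1_K$ with
$\Br(f)\cup f(S)\subset B^{1/p^n}$.
\item Suppose $p$ is odd. Then $(X,S)$ is definable over $F^s$ if and
only if there is a tame function $f:X\ra\PP^1_K$ with
$\Br(f)\cup f(S)\subset B$.
\end{enumerate}
\end{theorem}

The answer to the question from the introduction is a direct consequence.

\begin{corollary}
\label{count}
Suppose that $X$ has genus $g\geq 1$, or that $|S|\geq 3$. Let $d$ be the
least transcendence degree over $\FF_p$ of a field over which $(X,S)$ is
definable. Then
$$
\min_f\,|\Br(f)\cup f(S)|=d+3,
$$
where $f$ runs through the tame functions on $X$. In particular, the
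least number of branch points of a tame function on a curve of positive
genus is three more than the transcendence degree of its moduli field.
\end{corollary}

\proof
Let $t_1,\ldots,t_d$ be a transcendence basis for a field of definition
of least transcendence degree. Theorem \ref{main} (i), applied to
$B=\{0,1,\infty,t_1,\ldots,t_d\}$, shows that the minimum is at most
$d+3$.

Conversely, let $f$ be a tame function and $r=|\Br(f)\cup f(S)|$. Suppose
that $\Br(f)\cup f(S)$ lies in a set $B$ with two elements. Then the
Riemann--Hurwitz formula reads $2g-2=-|f^{-1}(B)|$. This forces $g=0$ and
$|S|\leq2$, which we have excluded. So $r\geq3$, and after a change of
coordinate we may assume that $B=\Br(f)\cup f(S)$ contains $0,1,\infty$.
Then $\FF_p(B)$ has transcendence degree at most $r-3$, and Proposition
\ref{rigidity} gives $d\leq r-3$.

The moduli field is the residue field of the point defined by $X$ in the
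coarse moduli space $M_g$ over $\FF_p$, or in the $j$-line if $g=1$. It
lies in every field of definition, and $X$ is definable over its
algebraic closure. This gives the last assertion.
\qed

\medskip\noindent
\emph{Proof of Theorem \ref{main}.}
In both statements, the existence of $f$ implies definability by
Proposition \ref{rigidity}, applied to $\overline{F}$ and to $F^s$,
respectively.

Suppose that $p$ is odd and that $(X,S)$ is definable over $F^s$. This
field is infinite. By Proposition \ref{existence} (i), the model over
$F^s$ has a tame function $h$ whose ramification points are
$F^s$-rational. So $A=\Br(h)\cup h(S)$ lies in $\PP^1(F^s)$, and $F=E_B$.
Corollary \ref{contraction} gives a contraction of $A$ to $B$. Its
composite with $h$ is the function required in (ii).

Now let $p$ be arbitrary, and suppose that $(X,S)$ is definable over
$\overline{F}$. Proposition \ref{existence} (ii) gives a tame function
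$h$ such that $A=\Br(h)\cup h(S)$ lies in $\PP^1(\overline{F})$. Choose
$n\geq1$ so large that the finite points of $A$ are separable over
$F^{1/p^{n-1}}$, and put $B'=B^{1/p^n}$. The field $E_{B'}$ contains the
$p$-th powers of the finite points of $B'$, and hence contains
$F^{1/p^{n-1}}$. So $A$ contracts to $B'$ by Corollary \ref{contraction}.
Composing with $h$, we obtain (i).
\qed

\medskip
If we do not insist on prescribed branch points, no extension of the
ground field is needed.

\begin{theorem}
\label{ground field}
Let $F$ be a field of characteristic $p>0$ and finite transcendence
degree $d$ over $\FF_p$, and let $X$ be a curve over $F$. Suppose that
one of the following holds:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The characteristic $p$ is odd and $F$ is infinite.
\item The field $F$ is perfect and $X$ has a tame function defined over
$F$.
\end{enumerate}
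Then there is a tame function $X\ra\PP^1_F$ defined over $F$ that has at
most $d+3$ branch points, all of them $F$-rational.
\end{theorem}

\proof
Take $K=\overline{F}$. We first find a tame function $h:X\ra\PP^1_F$ and
a set $B\subset\PP^1(F)$ containing $0,1,\infty$ such that $|B|\leq d+3$
and $\Br(h)\subset\PP^1(E_B^s)$.

In case (i), choose $h$ as in Proposition \ref{existence} (i). The curve
and the function descend to a finitely generated subfield $F_1\subset F$,
and the ramification divisor is \'etale over $F_1$. Since $\FF_p$ is
perfect, $F_1$ has a separating transcendence basis. Let $B$ consist of
this basis and $0,1,\infty$.

In case (ii), let $h$ be the given function and $u_1,\ldots,u_d$ a
transcendence basis of $F$. For large $n$, the finite branch points of
$h$ are separable over the field generated by the $u_i^{1/p^{n-1}}$. Let
$B$ consist of $0,1,\infty$ and the elements $u_i^{1/p^n}\in F$.

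In both cases, Proposition \ref{to lines} gives a tame function
$f\in F(x)$ that contracts $\Br(h)$ to $C_q(B^\times)$ for some $q$. Then
$(f\circ h)^{q-1}$ is a tame function defined over $F$. Its branch points
are among $0$, $\infty$, and the $b^{q-1}$ with $b\in B^\times$.
\qed

\begin{remarks}
(1) The Frobenius twist in Theorem \ref{main} (i) cannot be omitted. For
$t$ transcendental, the elliptic curve with $j$-invariant $t^{1/p}$ is
not definable over $\FF_p(t)^s$. By Proposition \ref{rigidity}, it has no
tame function branched only in $\{0,1,\infty,t\}$. We make no claim about
Theorem \ref{main} (ii) for $p=2$.

(2) Finite ground fields, which are excluded in Theorem
\ref{ground field} (i), are treated in \cite{KLW}. That paper also shows
that a curve over an infinite perfect field of characteristic two need
not have any tame function over this field. So the hypothesis in (ii) is
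needed.
\end{remarks}

\section{Connections with Hurwitz spaces and fundamental groups}

Put $k=\overline{\FF}_p$. The deformations of a tame function correspond
to the deformations of its branch points. So the Hurwitz spaces of tame
functions with $d+3$ branch points, taken up to automorphisms of $\PP^1$,
have dimension $d$. One might expect their images in $M_g$ to be very
special subvarieties. In fact, every subvariety occurs.

\begin{corollary}
\label{hurwitz}
Suppose $2g-2+n>0$, and let $Z\subset M_{g,n}\otimes k$ be an irreducible
closed subvariety of dimension $d$. Then there are an irreducible variety
$U$ with an \'etale map $U\ra M_{0,d+3}\otimes k$, a family
$\mathcal{X}\ra U$ of $n$-pointed curves of genus $g$, and a finite
$U$-morphism $f:\mathcal{X}\ra\PP^1_U$ with the following properties:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item Each fiber $f_u$ is a tame function. Its branch points and the
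images of the marked points lie among the $d+3$ points given by $u$.
\item The image of the classifying map $U\ra M_{g,n}\otimes k$ is a dense
subset of $Z$.
\end{enumerate}
\end{corollary}

\proof
Let $K$ be an algebraic closure of the function field $k(Z)$, and let
$(X,S)$ be the pointed curve over $K$ given by the generic point of $Z$.
By Theorem \ref{main} (i), there are a transcendence basis
$t_1,\ldots,t_d$ of $K$ and a tame function $f$ on $X$ with
$\Br(f)\cup f(S)\subset\{0,1,\infty,t_1,\ldots,t_d\}$. According to
Proposition \ref{rigidity}, the triple $(X,S,f)$ descends to a finite
separable extension of $k(t_1,\ldots,t_d)$. The latter is the function
field of $M_{0,d+3}\otimes k$, with universal sections
$0,1,\infty,t_1,\ldots,t_d$. Spread the triple out over a variety $U$
that is \'etale over $M_{0,d+3}\otimes k$. After shrinking $U$, the
ramification indices are constant and (i) holds. The classifying map
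sends the generic point of $U$ to that of $Z$, which gives (ii).
\qed

\medskip
Finally, Theorem \ref{main} shows that the tame fundamental group of a
single punctured line contains, as subquotients, those of all curves with
the same parameters.

\begin{corollary}
\label{groups}
Let $B\subset\PP^1(K)$ be a finite set containing $0,1,\infty$, and
suppose that $(X,S)$ is definable over the algebraic closure of
$\FF_p(B)$. Then $\pi_1^t(X-S)$ is a quotient of an open subgroup of
$\pi_1^t(\PP^1_K-B)$.
\end{corollary}

\proof
Choose $f$ and $B'=B^{1/p^n}$ as in Theorem \ref{main} (i). Since $f$ is
tame, $\pi_1^t(X-f^{-1}(B'))$ is an open subgroup of
$\pi_1^t(\PP^1_K-B')$. It surjects onto $\pi_1^t(X-S)$, because
$S\subset f^{-1}(B')$. The automorphism $a\mapsto a^{p^n}$ of $K$ induces
an isomorphism of schemes between $\PP^1_K-B'$ and $\PP^1_K-B$, so their
tame fundamental groups are isomorphic.
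\qed

\medskip
For example, the tame fundamental group of every curve over
$\overline{\FF_p(t)}$, with any number of punctures, is a quotient of an
open subgroup of $\pi_1^t(\PP^1-\{0,1,\infty,t\})$.

\end{document}
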